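\documentclass{amsart}
\usepackage{amssymb, amsmath, a4wide}

\newcommand\Q{\mathbb{Q}}
\newcommand\Qbar{\overline{\mathbb{Q}}}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\renewcommand\P{\mathbb{P}}
\renewcommand\O{\mathcal{O}}
\newcommand\sA{\mathcal{A}}
\newcommand\fA{\mathfrak{A}}
\newcommand\fB{\mathfrak{B}}
\newcommand\hh{\hat h}
\DeclareMathOperator\hgt{ht}
\DeclareMathOperator\Gal{Gal}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Sel{Sel}
\DeclareMathOperator\Sha{Sha}
\DeclareMathOperator\Reg{Reg}
\DeclareMathOperator\Spec{Spec}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\Tr{Tr}
\DeclareMathOperator\dist{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

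\title{Finding rational points on abelian varieties in quasi-polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given an abelian variety $A$ of dimension $g$ over $\Q$, belonging to a fixed
algebraic family and defined by parameters of height at most $H$, we show that
the rational points on $A$ of logarithmic height at most $h$ can be listed in
time $H^{O((\log h)^{20g+1})}$. The algorithm is deterministic and
unconditional, and it needs no information about the Mordell--Weil group.
By contrast, a search on $A$, or on its coverings of any fixed degree, takes
time exponential in $h$. The result extends to number fields and to curves of
positive genus. We deduce that $A(\Q)$ can be computed in time
quasi-polynomial in $H$, the regulator and the order of the Tate--Shafarevich
group. Under the conjecture of Birch and Swinnerton-Dyer and the expected
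functional equation, this time is $\exp\big((\log H)^{O(1)}\big)$.
\end{abstract}

\maketitle

\section{Introduction}

The standard methods for determining the rational points on a curve start from
generators of the Mordell--Weil group of its Jacobian, or of a subgroup of
finite index. Computing the Mordell--Weil group of an abelian variety $A$
involves two tasks. One has to bound the rank from above, which is done by
descent, and one has to find enough points to meet the bound. The second task
is hard because generators can be very large.

Descent helps here too. Every point of $A(\Q)$ lifts to one of finitely many
$n$-coverings of $A$, and on a good model of the covering the lift has smaller
height. With this application in mind, Flynn, Testa and van Luijk~\cite{FTvL}
constructed explicit models of the two-coverings of Jacobians of curves of
genus two; see \cite{FY,FL} for later developments. Bruin and Stoll~\cite{BS}
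had used a partial four-descent to find a generator of canonical height about
$95$ on such a Jacobian. On an elliptic curve, Fisher~\cite{Fisher} reached
height $642$ by twelve-descent.

A descent of fixed degree only improves the constant in a running time of the
form $e^{ch}$, where $h$ is the logarithmic height of the point sought. The
same holds for sieving, as in~\cite{MS}, and for the lattice method of Elkies,
which takes time $O(e^{(2/d+\varepsilon)h})$ on a curve of degree~$d$
\cite[Section~2.4]{Elkies}. Heegner points do much better, but only for
special varieties, such as elliptic curves over $\Q$ of analytic rank one. We
know of no published general method whose running time is subexponential
in~$h$. Following Manin~\cite{Manin}, one can bound the heights of generators
by assuming the conjecture of Birch and Swinnerton-Dyer
(see~\cite{Hindry,Surroca}). These bounds are exponential in the length of the
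equations of $A$, so the resulting algorithm is doubly exponential.

The purpose of this paper is to remove one exponential. Let $A$ vary in an
algebraic family of abelian varieties of dimension $g$, for instance the
family of all Jacobians of curves $y^2=f(x)$ of genus two, and let $H$ bound
the numerators and denominators of its parameters. We prove in
Theorem~\ref{main} that all points of $A(\Q)$ of logarithmic height at most
$h$ can be listed, deterministically and unconditionally, in time
\begin{equation}\label{time}
H^{\,c\,(\log h)^{20g+1}},
\end{equation}
where $c$ depends only on the family. There is no hypothesis on the rank or on
the Tate--Shafarevich group $\Sha$. The same bound holds for curves of genus
$g\geq 1$ and for two-coverings (Corollary~\ref{curves}).

We then give an algorithm for the group $A(\Q)$ itself. Its output is
unconditionally correct, and if $\Sha$ is finite then it stops within time
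$$
\exp\big(c\,(\log Z)^{\kappa}\big),\qquad Z=H\cdot\max(1,\Reg)\cdot\#\Sha,
$$
where $\Reg$ is the regulator and $\kappa$ depends only on $g$
(Theorem~\ref{MW}). Within the same time it decides whether a given
two-covering has a rational point. The standard conjectures imply $Z\leq H^c$
(Corollary~\ref{BSD}). All of this carries over to number fields of bounded
degree (Remark~\ref{numberfields}). These are results on complexity: we have
not optimized the exponents, and the algorithms are not practical as they
stand. We do not prove that $\Sha$ is finite.

The idea is to use an $n$-covering with $n$ about as large as $h$. Its natural
model lies in a projective space of dimension about $n^g$, and we need
coordinates there in which the lifted point is small. The LLL algorithm loses
a factor exponential in the dimension, which would cancel the whole gain. We
therefore take $n$ to be the square of a product of primes $q=O(\log h)$. Each
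$q$ contributes a matrix algebra of degree $q^{2g}$ that acts on the
coordinates. These algebras commute, and we reduce each of them separately.
The outcome is that every rational point of height at most $h$ has a
description of length $(\log h)^{O(1)}\log H$, from which it can be recovered
by solving equations in a fixed number of variables (Theorem~\ref{short}).
The algorithm runs through all such descriptions.

The closest earlier work is that of Fisher~\cite{Fisher}, who combined two
coverings of an elliptic curve of suitable coprime degrees by a tensor product
of Heisenberg representations. He pointed out that the behaviour of the height
comparison as $n$ grows was unknown, and this is what we have to control. Our
algebras are analogues of the obstruction algebras of~\cite{CFOSS}. Reduction
with respect to a Heisenberg-invariant inner product comes from~\cite{CFS}, and
small elements of rank one in matrix algebras are used in~\cite{CFOSS,IRS}.
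Coverings of large degree were used to count points in~\cite{EV}, and products
of many small primes underlie Poonen's heuristic for the Mordell--Weil
sieve~\cite{Poonen}.

In Section~\ref{setup} we fix conventions on families, heights and algorithms.
In Section~\ref{action} we describe the action of $A[n]$ on forms of degree
$n$ and prove a height estimate that is uniform in $n$. In Section~\ref{twist}
we twist this action by a rational point and obtain the short description of
the point. Section~\ref{search} contains the search algorithm, and in
Section~\ref{group} we apply it to the Mordell--Weil group. The estimate for
Selmer groups needed there is proved in Appendix~\ref{appendix}.

\section{Set-up}\label{setup}

We view $\Qbar$ as a subfield of $\C$ and write $\hgt$ for the absolute
logarithmic Weil height on projective space. All algorithms are deterministic,
and time is measured in bit operations.

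\begin{definition}
A family of abelian varieties of dimension $g\geq1$ consists of a locally
closed subvariety $B$ of an affine space over $\Q$ and an abelian scheme
$\sA\to B$ of relative dimension $g$, embedded in some $\P^M_B$. For
$b\in B(\Q)$ we let $A\subset\P^M$ be the fibre above $b$, and we let $H$ be
the maximum of $3$ and the absolute values of the numerators and denominators
of the coordinates of $b$.
\end{definition}

The Jacobians of the members of any algebraic family of smooth projective
curves of positive genus form such a family. From now on the family is fixed,
and $b$ is part of the input. The letter $c$ denotes positive constants that
depend only on the family and may change from line to line.

We make two reductions. First, we may partition $B$ into finitely many locally
closed pieces, so by noetherian induction we may shrink $B$ at will. Second,
we may change the embedding. Indeed, a morphism over $B$ is given by finitely
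many polynomial formulas, so it can be evaluated in polynomial time and takes
points of height at most $h$ to points of height at most $c(h+\log H)$.
Replace $L=\O(1)$ by $(L\otimes[-1]^*L)^3$. By~\cite{Koizumi} we may then
assume that $L$ is symmetric and that, for each $a\geq1$, the part of degree
$a$ of the homogeneous coordinate ring of $A$ is
$$
W_a={\rm H}^0(A,L^a).
$$
Its dimension is $\chi a^g$, where $\chi=M+1$.

We may also assume that $B=\Spec (R\otimes\Q)$ for a finitely generated ring
$R$, that $\sA$ extends to an abelian scheme in $\P^M_R$, and that the
following are given over $R$:
\begin{itemize}
\item forms that generate the homogeneous ideal of each fibre $A$;
\item a vector $o$ representing the origin $O$, and local parameters
$z_1,\dots,z_g$ along $O$;
\item linear forms defining $[-1]$, and a complete system of addition laws;
\item a tuple $\Phi$ of quartic forms without common zero on the abelian
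scheme, defining $[2]$, with $\Phi(o)=o$.
\end{itemize}
Let $\Delta$ be the least common denominator of the values at $b$ of a fixed
set of generators of $R$. Then $\Delta\leq H^c$, and $A$ has good reduction at
all primes not dividing $\Delta$. Each fixed $f\in R$ satisfies
\begin{equation}\label{values}
|f(b)|\leq H^c\qquad\mbox{and}\qquad |f(b)|_p\leq|\Delta|_p^{-c}
\quad\mbox{for all primes } p.
\end{equation}

For $p\leq\infty$, let $|x|_p$ be the maximum norm on $\C_p^{M+1}$. Fix
identities over $R$ that express a power of each coordinate in terms of $\Phi$
and the equations of $A$. Together with \eqref{values} they give numbers
$\beta_p\geq0$, almost all zero, such that
$\big|\log|\Phi(x)|_p-4\log|x|_p\big|\leq3\beta_p$ for all nonzero $x$ on the
cone over $A$, and $\sum_p\beta_p\leq c\log H$. Hence the limit
$G_p(x)=\lim_k 4^{-k}\log|\Phi^k(x)|_p$ exists and
\begin{equation}\label{green}
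\big|G_p(x)-\log|x|_p\big|\leq\beta_p .
\end{equation}
Summing the $G_p$ over the places of a number field, with the usual weights,
gives the canonical height $\hh$. In particular
\begin{equation}\label{difference}
|\hh-\hgt|\leq c\log H\quad\mbox{on } A(\Qbar).
\end{equation}
For a section $F$ of $L^a$ we set $\|F(x)\|_p=|F(x)|_p\exp(-aG_p(x))$. This is
the canonical metric on $L^a$, rigidified by $o$. Canonical metrics are
bounded and compatible with tensor products and with pull-back by
homomorphisms, and isomorphisms of rigidified line bundles are isometries
\cite[Section~9.5]{BG}. Thus $[m]^*L\cong L^{m^2}$ and the isomorphism of the
theorem of the cube are isometries.

Linear algebra and factorization of polynomials over number fields take
polynomial time, and so does the decomposition of an \'etale $\Q$-algebra into
fields with primitive elements \cite{Lenstra,LS}. We also need the following.

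\begin{lemma}\label{solve}
Given polynomials in a fixed number of variables over a number field
$k\subset\C$, one can compute in polynomial time a finite set of algebraic
common zeros that contains every isolated common zero.
\end{lemma}
\begin{proof}
Treat a primitive element of $k$ as a further variable, subject to its minimal
polynomial, and separate real and imaginary parts. We obtain a real algebraic
set defined over $\Q$ in a space of fixed dimension. A cylindrical
decomposition adapted to this set, with an algebraic sample point in each
cell, can be computed in polynomial time~\cite{Collins}. Every isolated point
is a cell.
\end{proof}

\section{The action by the $n$-torsion subgroup}\label{action}

Let $m>1$ be a squarefree integer coprime to $2\chi$, and set $n=m^2$ and
$W=W_n\otimes\Qbar$. Throughout this section and the next, $q$ denotes a prime
factor of $m$. Let $s=(s_0,\dots,s_M)$ be the tuple of elements of $W_n$ that
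defines $[m]$ and satisfies $s(o)=o$. Let $\iota$ be the automorphism of $W_n$
induced by $[-1]$; it is well defined up to a scalar.

For $T\in A[n]$, with translation map $t_T$, we have $t_T^*L^n\cong L^n$. By a
\emph{lift} of $T$ we mean an automorphism of $W$ obtained by composing
$t_T^*$ with such an isomorphism. Two lifts of $T$ differ by a scalar, and the
product of lifts of $S$ and $T$ is a lift of $S+T$. The commutator of these
lifts is a scalar $\langle S,T\rangle\in\mu_n$. The commutator pairing is
nondegenerate on the group of all points whose translations preserve the class
of $L^n$, and this group has order $\chi^2n^{2g}$
\cite[Sections~16 and~23]{Mumford}. The groups $A[q^2]$ are among its Sylow
subgroups. They are therefore mutually orthogonal, and the pairing is
nondegenerate on each of them.

\begin{lemma}\label{lifts}
Each $T\in A[n]$ has a unique lift $\gamma_T$ with $\gamma_T^n=1$ and
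$\iota\gamma_T\iota^{-1}=\gamma_T^{-1}$. These lifts have the following
properties.
\begin{enumerate}
\item We have $\sigma(\gamma_T)=\gamma_{\sigma T}$ for all
$\sigma\in\Gal(\Qbar/\Q)$.
\item We have $\gamma_S\gamma_T\in\mu_n\cdot\gamma_{S+T}$, and
$\gamma_S\gamma_T=\gamma_{S+T}$ if $\langle S,T\rangle=1$.
\item If $T\in A[m]$, then $\gamma_Ts_i=s_i$ for all $i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\gamma$ be any lift of $T$. Then $\alpha=\gamma^n$ and
$\beta=\iota\gamma\iota^{-1}\gamma$ are lifts of $O$, hence scalars. Raising
$\iota\gamma\iota^{-1}=\beta\gamma^{-1}$ to the $n$-th power gives
$\alpha^2=\beta^n$. The lift $\lambda\gamma$ is as required if and only if
$\lambda^n\alpha=\lambda^2\beta=1$. As $n$ is odd, these equations have the
unique solution
\begin{equation}\label{lambda}
\lambda=\beta^{(n-1)/2}/\alpha .
\end{equation}
Uniqueness implies (1) and the second half of (2). The first half follows from
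$(\gamma_S\gamma_T)^n=\langle T,S\rangle^{n(n-1)/2}=1$. If $T\in A[m]$, then
$[m]\circ t_T=[m]$, so some lift $\gamma$ of $T$ fixes all $s_i$. Since
$\iota$ preserves the span of the $s_i$, this lift has $\alpha=\beta=1$.
\end{proof}

\begin{definition}
Let $\fA_q\subset\End(W)$ be the $\Qbar$-algebra spanned by the $\gamma_T$
with $T\in A[q^2]$, and set $e_q=q^{-2g}\sum_{T\in A[q]}\gamma_T$.
\end{definition}

The algebras $\fA_q$ for different $q$ commute with each other.

\begin{lemma}\label{matrix}
Set $N=q^{2g}$. The $\gamma_T$ with $T\in A[q^2]$ form a basis of $\fA_q$, and
$\fA_q$ is isomorphic to the algebra of $N\times N$ matrices. The matrix trace
satisfies $\tr\gamma_T=0$ for $T\neq O$. The element $e_q$ is an idempotent of
rank one in $\fA_q$, and $e_qs_i=s_i$ for all $i$.
\end{lemma}
\begin{proof}
Conjugation by $\gamma_S$ multiplies $\gamma_T$ by $\langle S,T\rangle$. By
nondegeneracy, the $\gamma_T$ are thus linearly independent and the centre of
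$\fA_q$ is $\Qbar$. The algebra is semisimple, being spanned by a finite
group, and it has dimension $q^{4g}$. So it is a matrix algebra of degree $N$.
For $T\neq O$, the element $\gamma_T$ is conjugate to a different multiple of
itself and has trace zero. By Lemma~\ref{lifts}(3) the $\gamma_T$ with
$T\in A[q]$ form a group that fixes each $s_i$. Hence $e_q$ is an idempotent
that fixes each $s_i$, and its trace is $q^{-2g}N=1$.
\end{proof}

The point of the next proposition is that its error term does not depend
on~$n$.

\begin{proposition}\label{height}
For every $Q\in A(\Qbar)$, the projective point with coordinates
$(\gamma_Ts_i)(Q)$, for $T\in A[n]$ and $0\leq i\leq M$, has height at most
$n\hh(Q)+c\log H$.
\end{proposition}
\begin{proof}
Fix $T$ and an embedding $\Qbar\to\C_p$ with $p\leq\infty$. Let
$\varphi\colon t_T^*L^n\to L^n$ be the isomorphism that defines $\gamma_T$,
and let $\psi(x)$ be the logarithm of its norm at $x\in A(\C_p)$. Then $\psi$
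is bounded, and
$$
\|(\gamma_TF)(x)\|_p=e^{\psi(x)}\,\|F(x+T)\|_p\qquad\mbox{for all } F\in W.
$$
The section $\varphi(x+y)\varphi(x)^{-1}\varphi(y)^{-1}\varphi(O)$ trivializes
a line bundle on $A\times A$. The theorem of the cube, restricted to
$A\times A\times\{T\}$, trivializes the same bundle isometrically. Two
trivializations differ by a constant, so $\psi(x+y)-\psi(x)-\psi(y)+\psi(O)$ is
constant, and it vanishes at $x=y=O$. Thus $\psi-\psi(O)$ is a bounded
homomorphism to $\R$, which means that $\psi$ is constant. From $\gamma_T^n=1$
we get $\psi=0$.

Since $[m]^*L\cong L^n$ is an isometry, we have $G_p(s(x))=nG_p(x)$, so
\eqref{green} gives $\|s_i(x)\|_p\leq e^{\beta_p}$ for all $x$. It follows that
$$
\log|(\gamma_Ts_i)(x)|_p\leq nG_p(x)+\beta_p
$$
for all $T$ and $i$ and all $x$ on the cone over $A$. Now take for $x$ a
vector representing $Q$ and sum over all places.
\end{proof}

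\section{The twist attached to a rational point}\label{twist}

We keep the notation of Section~\ref{action}. Take $P\in A(\Q)$ and choose
$Q\in A(\Qbar)$ with $nQ=P$. The cocycle $\xi_\sigma=\sigma Q-Q$ defines the
$n$-covering of $A$ to which $P$ lifts. We fix a vector representing $Q$, and
write $F(Q)$ for the value of $F\in W$ at this vector.

\begin{lemma}\label{tau}
There are scalars $\lambda_\sigma$ such that the maps
$\tau_\sigma\colon F\mapsto\lambda_\sigma\gamma_{\xi_\sigma}\sigma(F)$ define a
continuous semilinear action of $\Gal(\Qbar/\Q)$ on $W$ satisfying
\begin{equation}\label{evaluation}
(\tau_\sigma F)(Q)=\sigma\big(F(Q)\big).
\end{equation}
\end{lemma}
\begin{proof}
If $F$ vanishes at $Q$, then $\sigma(F)$ vanishes at $Q+\xi_\sigma$, so
$\gamma_{\xi_\sigma}\sigma(F)$ vanishes at $Q$. Hence there is a unique
$\lambda_\sigma$ for which \eqref{evaluation} holds. By the cocycle relation
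and Lemma~\ref{lifts}, the maps $\tau_\sigma\tau_\rho$ and $\tau_{\sigma\rho}$
differ by a scalar, and by \eqref{evaluation} this scalar is $1$. If $\sigma$
fixes the vector representing $Q$, then $\tau_\sigma=\sigma$, so the action is
continuous.
\end{proof}

Let $V$ be the $\Q$-vector space of invariants of this action, so that
$W=V\otimes\Qbar$. The Galois group acts on $\End(W)$ by
$\sigma*x=\tau_\sigma x\tau_\sigma^{-1}$. We have
\begin{equation}\label{star}
\sigma*(a\gamma_T)=\sigma(a)\,\langle\xi_\sigma,\sigma T\rangle\,\gamma_{\sigma T}
\qquad(a\in\Qbar),
\end{equation}
so this action preserves $\fA_q$. Its invariants form a central simple
$\Q$-algebra $\fB_q$ with $\fB_q\otimes\Qbar=\fA_q$.

\begin{lemma}\label{split}
The algebra $\fB_q$ is a matrix algebra over $\Q$.
\end{lemma}
\begin{proof}
Let $\delta$ be the index of $\fB_q$; it divides $q^{2g}$. The simple
$\fB_q$-module has dimension $q^{2g}\delta$ over $\Q$. Since $\fB_q$ acts on
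$V$, this number divides $\dim V=\chi m^{2g}$. As $m$ is squarefree and
$q\nmid\chi$, we get $\delta=1$.
\end{proof}

We may therefore write $\fB_q=\End(U_q)=U_q\otimes U_q^*$, where $U_q$ is a
$\Q$-vector space of dimension $q^{2g}$.

\begin{definition}\label{defsmall}
An element of $\fA_q$ is small if each of its coefficients with respect to the
basis $(\gamma_T)_T$ is an algebraic integer of degree at most $q^{8g}$, all
of whose conjugates have absolute value at most $\Delta\, q^{8g^2+6g+1}$.
\end{definition}

Note that this notion does not depend on $P$.

\begin{proposition}\label{reduction}
There are a nonzero $u^*_q\in U_q^*$ and a basis of $U_q$ such that
$u\otimes u^*_q$ is small for every $u$ in this basis.
\end{proposition}
\begin{proof}
Write $U=U_q$ and $N=q^{2g}$. Set $Q_q=(n/q^2)Q$, so that $q^2Q_q=P$. The
field $E=\Q(A[q^2],Q_q)$ is Galois over $\Q$ of degree $d\leq q^{8g^2+4g}$,
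and it is unramified outside $q\Delta$. At a prime $\mathfrak p$ with
ramification index $e$, the exponent of the different is at most
$e-1+v_{\mathfrak p}(e)$ \cite[Section~III.6]{Serre}. Hence the different of
$E$ divides the integer $D=q\Delta d$.

We first choose a lattice in $U$. The $q$-primary part of $\xi_\sigma$
vanishes exactly when $\sigma$ fixes $Q_q$. The roots of unity that occur in
\eqref{star} and in Lemma~\ref{lifts}(2), for points of $A[q^2]$, lie in $E$ by
Lemma~\ref{lifts}(1). It follows that $\bigoplus_{T\in A[q^2]}\O_E\gamma_T$ is
a ring on which $\Gal(E/\Q)$ acts through \eqref{star}. Its invariants form an
order $\Lambda$ in $\fB_q$. Let $\Gamma\subset U$ be a lattice that is stable
under $\Lambda$, and let $\Gamma^*\subset U^*$ be its dual.

Next we choose an inner product. The group
$\{\zeta\gamma_T:\zeta\in\mu_n,\ T\in A[q^2]\}$ acts on $U\otimes\C$. By
\eqref{star} it is stable under the complex conjugation of $\End(U)\otimes\C$.
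Take any inner product on $U\otimes\R$, extend it to a Hermitian form, and
average over this group. The result is again real on $U\otimes\R$, and every
$\gamma_T$ is unitary for it.

By the transference theorem of Banaszczyk~\cite[Theorem~2.1]{Ban}, the product
of the last successive minimum of $\Gamma$ and the first of $\Gamma^*$ is at
most $N$. So there are a nonzero $u^*\in\Gamma^*$ and $N$ linearly independent
vectors $u\in\Gamma$ with $|u|\cdot|u^*|\leq N$. Fix one such $u$ and set
$x=u\otimes u^*\in\End(\Gamma)$. By Lemma~\ref{matrix} we have
$$
Nx=\sum_{T\in A[q^2]}a_T\gamma_T,\qquad\mbox{where}\quad
a_T=\tr(x\gamma_T^{-1})=u^*(\gamma_T^{-1}u).
$$
As $\gamma_T$ is unitary, we get $|a_T|\leq N$. From $\sigma*x=x$ and
\eqref{star} we find
$$
\sigma(a_T)=\langle\xi_\sigma,\sigma T\rangle^{-1}a_{\sigma T}.
$$
So all conjugates of $a_T$ have absolute value at most $N$. The same formula
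shows that $a_T$ lies in $\Q(T,Q_q)$, a field of degree at most
$q^{4g}\cdot q^{4g}$.

It remains to bound the denominator of $a_T$. For $\omega\in\O_E$, the element
$w=\sum_{\sigma\in\Gal(E/\Q)}\sigma*(\omega\gamma_T^{-1})$ lies in
$\Lambda\subset\End(\Gamma)$. Therefore
$$
\Tr_{E/\Q}(\omega a_T)=\tr(xw)\in\Z .
$$
Thus $a_T$ lies in the inverse different, and $Da_T$ is an algebraic integer.
Since $ND\leq\Delta q^{8g^2+6g+1}$, the element $NDx$ is small. We take
$u^*_q=NDu^*$.
\end{proof}

We now combine the primes $q$.

\begin{theorem}\label{short}
Let $P\in A(\Q)$ satisfy $\hh(P)\leq n$, and let $nQ=P$. Then there exist
\begin{itemize}
\item a point $S\in A[n]$ and indices $i_0,\dots,i_g\in\{0,\dots,M\}$,
\item small elements $x_{q,0},\dots,x_{q,g}\in\fA_q$ for each prime $q\mid m$, and
\item integers $r_0,\dots,r_g$ of absolute value at most $\prod_{q\mid m}(qH)^c$,
\end{itemize}
such that, with $F_j=\big(\prod_{q\mid m}x_{q,j}\big)\gamma_Ss_{i_j}$, the
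point $Q$ is an isolated solution on $A$ of the equations
\begin{equation}\label{system}
r_0F_j=r_jF_0\qquad(1\leq j\leq g).
\end{equation}
\end{theorem}
\begin{proof}
For each $q$, let $X_q\subset\fB_q$ be the set of the $q^{2g}$ small elements
$u\otimes u_q^*$ of Proposition~\ref{reduction}. By Lemma~\ref{matrix} we can
write $e_q=v_q\otimes v_q^*$ with $v_q\in U_q\otimes\Qbar$ and
$v_q^*\in U_q^*\otimes\Qbar$. For all $T\in A[q^2]$ we then have
\begin{equation}\label{rankone}
(u\otimes u_q^*)\,\gamma_T\,e_q=u_q^*(\gamma_Tv_q)\cdot u\otimes v_q^* .
\end{equation}
The $\gamma_T$ span $\fA_q$, so there is a point $S_q\in A[q^2]$ with
$u_q^*(\gamma_{S_q}v_q)\neq0$. Set $S=\sum_qS_q$, and let $\mathcal F$ be the
set of all forms
$$
F=\Big(\prod_qx_q\Big)\gamma_Ss_i=\Big(\prod_qx_q\gamma_{S_q}e_q\Big)s_i
\qquad(x_q\in X_q,\ 0\leq i\leq M).
$$
The two expressions agree by Lemmas~\ref{lifts} and~\ref{matrix}.

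We claim that for each $\sigma$ there is a scalar $\nu_\sigma$ with
$\tau_\sigma F=\nu_\sigma F$ for all $F\in\mathcal F$. Set
$S'=\xi_\sigma+\sigma S$, with primary components $S'_q$. The $x_q$ commute
with $\tau_\sigma$, and $s_i$ has rational coefficients. Hence
$$
\tau_\sigma F=\lambda_\sigma\Big(\prod_qx_q\Big)\gamma_{\xi_\sigma}\gamma_{\sigma S}\,s_i
=\lambda_\sigma\zeta\,\Big(\prod_qx_q\gamma_{S'_q}e_q\Big)s_i,
$$
where $\zeta\in\mu_n$ is defined by
$\gamma_{\xi_\sigma}\gamma_{\sigma S}=\zeta\gamma_{S'}$. By \eqref{rankone},
the claim holds with
$$
\nu_\sigma=\lambda_\sigma\zeta\prod_q
\frac{u_q^*(\gamma_{S'_q}v_q)}{u_q^*(\gamma_{S_q}v_q)} .
$$
In view of \eqref{evaluation}, it follows that $F(Q)/F'(Q)\in\Q$ for all
$F,F'\in\mathcal F$ with $F'(Q)\neq0$.

Again by \eqref{rankone}, the $\Qbar$-span of $X_q\gamma_{S_q}e_q$ contains
$e_q$. So the span of $\mathcal F$ contains $s_0,\dots,s_M$. These forms define
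the composition of the \'etale map $[m]$ with the embedding $A\subset\P^M$.
Their first-order jets at $Q$ therefore span the $(g+1)$-dimensional space of
all first-order jets of $L^n$ at $Q$. Choose $F_0,\dots,F_g\in\mathcal F$ whose
jets form a basis, with $F_0(Q)\neq0$. Then
$$
\big(F_0(Q):\dots:F_g(Q)\big)=(r_0:\dots:r_g)
$$
for coprime integers $r_j$, and the functions $F_j/F_0-r_j/r_0$ are local
parameters at $Q$. Thus $Q$ is an isolated solution of \eqref{system}.

Finally, expand the product defining $F_j$. This writes $F_j$ as a linear
combination of the $\prod_q q^{4g}$ forms $\gamma_Ts_{i_j}$ with $T\in A[n]$.
The coefficients are algebraic integers whose conjugates have absolute value
at most $\prod_q\Delta q^{8g^2+6g+1}$. Proposition~\ref{height} gives
$$
\log\max_j|r_j|\leq n\hh(Q)+c\sum_{q\mid m}\log(qH),
$$
and we have $n\hh(Q)=\hh(P)/n\leq1$.
\end{proof}

\section{Searching for points}\label{search}

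The objects of Section~\ref{action} do not depend on $P$, and they are cheap
to compute.

\begin{lemma}\label{compute}
The forms $s_i$, the field $\Q(A[n])$, the points $T\in A[n]$ and the matrices
of the $\gamma_T$ can be computed in time $(n\log H)^c$.
\end{lemma}
\begin{proof}
The number of variables is fixed, so we can compute in $W_a$ by linear algebra
in time polynomial in $a$ and the size of the data. Let $\phi\colon A\to A$ be
a surjective morphism with $\phi^*L^a\cong L^{a'}$, and let
$\phi^*\colon W_a\to W_{a'}$ be the induced map, defined up to a scalar.
Suppose we know a tuple $\Psi$ of forms, not all zero on $A$, that represents
$\phi$ as a rational map. Consider the linear conditions
\begin{equation}\label{linear}
\gamma(F)\cdot F'(\Psi)=\gamma(F')\cdot F(\Psi)\quad\mbox{on } A
\qquad(F,F'\in W_a)
\end{equation}
on a linear map $\gamma\colon W_a\to W_{a'}$. They say that the rational
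function $\gamma(F)/\phi^*F$ is independent of $F\neq0$. This function is
regular, because the $\phi^*F$ have no common zero, so it is constant. Hence
solving \eqref{linear} yields $\phi^*$ up to a scalar.

For $\phi=[m]$ we obtain $\Psi$ by $O(\log m)$ doublings and additions, each
time using an addition law that does not vanish identically. Its degree is at
most $m^c$ and its coefficients have at most $m^c\log H$ digits. Taking $a=1$
and $a'=n$ gives $s$. The map $[n]$ is given by $s\circ s$, so
Lemma~\ref{solve} finds $A[n]$. This group has $2g$ generators, each of degree
at most $n^{2g}$, so we can construct $\Q(A[n])$. Taking $a=a'=n$ and
$\phi=[-1]$ or $\phi=t_T$ gives $\iota$ and a lift of $T$, which we normalize
by \eqref{lambda}.
\end{proof}

We can now prove our main result.

\begin{theorem}\label{main}
For every family of abelian varieties of dimension $g$ there are a constant
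$c$ and a deterministic algorithm that, given $b\in B(\Q)$ and an integer
$h\geq3$, lists all $P\in A(\Q)$ with $\hgt(P)\leq h$ in time at most
$H^{c(\log h)^{20g+1}}$.
\end{theorem}
\begin{proof}
If $h\leq\log H$, then we test all points of $\P^M(\Q)$ of height at most $h$,
in time $H^c$. Suppose $h>\log H$. Then the change of embedding in
Section~\ref{setup} only multiplies $h$ by a constant, and by
\eqref{difference} the points we seek satisfy $\hh(P)\leq ch$. Let $m$ be the
product of the primes $q\leq y$ with $q\nmid2\chi$, where $y$ is the least
integer for which $n=m^2$ exceeds this bound. Chebyshev's estimates give
$$
y\leq c\log h,\qquad n\leq e^{cy},\qquad\sum_{q\mid m}\log(qH)\leq cy\log H .
$$
After applying Lemma~\ref{compute}, we run through all data
$S$, $i_j$, $x_{q,j}$, $r_j$ that are allowed by Theorem~\ref{short}. For each
choice we apply Lemma~\ref{solve} to \eqref{system} and the equations of $A$,
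on each standard affine chart of $\P^M$. For each solution $Q$ obtained, we
compute $nQ=s(s(Q))$, and we keep this point if it is rational and has height
at most $h$. By Theorem~\ref{short}, no point is missed.

We now count the choices. The minimal polynomial of a coefficient of a small
element of $\fA_q$ has degree at most $q^{8g}$, and its integer coefficients
have absolute value at most $(qH)^{cq^{8g}}$. There are at most
$(qH)^{cq^{16g}}$ such polynomials. For each $q$ we need $(g+1)q^{4g}$ of them.
So the number of systems of minimal polynomials is at most
$$
\prod_{q\mid m}(qH)^{cq^{20g}}\leq H^{cy^{20g+1}} .
$$
There are at most $H^{cy}$ choices for $S$, the $i_j$ and the $r_j$.

For each system of minimal polynomials $f$, we form the tensor product over
$\Q$ of $\Q(A[n])$ and all the fields $\Q[X]/(f)$. This is an \'etale algebra
of dimension at most
$$
n^{4g^2}\prod_{q\mid m}q^{8g(g+1)q^{4g}}\leq\exp(cy^{4g+1}).
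$$
Its factors and their complex embeddings account for all choices of roots of
the polynomials. Decomposing the algebra, forming the $F_j$, solving
\eqref{system} and evaluating $s\circ s$ all take time polynomial in this bound,
in $n$ and in $\log H$. The total time is thus at most $H^{cy^{20g+1}}$.
\end{proof}

\begin{corollary}\label{curves}
Let $\mathcal X\subset\P^{M'}_B$ be a closed subscheme with a finite
$B$-morphism to a family of abelian varieties of dimension $g$. Then the
rational points of height at most $h$ on the fibre $\mathcal X_b$ can be listed
in time \eqref{time}. In particular this holds for every family of
two-coverings, and for every family of smooth, projective, geometrically
connected curves of genus $g\geq1$.
\end{corollary}
\begin{proof}
As before we may assume $h>\log H$. The points in question then map to points
of $A(\Q)$ of height at most $ch$. We list the latter by Theorem~\ref{main} and
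compute the fibres above them by Lemma~\ref{solve}. For a family of curves of
degree $e$, we use the finite morphism to the Jacobian that sends $x$ to the
class of $\O(1)\otimes\O(-ex)$.
\end{proof}

\begin{remark}\label{numberfields}
Let $k=\Q[X]/(f)$ be a number field of fixed degree, with $f$ monic, and let
$b\in B(k)$. The coefficients of $f$ and the coordinates of $b$ in the power
basis form a rational point on a variety $B'$; we now define $H$ by means of
this point. The Weil restrictions from $k$ to $\Q$ of the $\sA_b$ are fibres of
a family of abelian varieties of dimension $g[k:\Q]$ over $B'$. Over the finite
\'etale cover of $B'$ that splits $f$, this family is a product of pull-backs
of $\sA$, so heights again correspond up to replacing $h$ by $c(h+\log H)$.
Thus the results of this section and the next hold over $k$, with $g$ replaced
by $g[k:\Q]$.
\end{remark}

\section{The Mordell--Weil group}\label{group}

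Let $r$ be the rank of $A(\Q)$, let $A^\vee$ be the dual abelian variety, and
let $\Reg$ be the regulator of the height pairing between $A(\Q)$ and
$A^\vee(\Q)$. The following crude estimates are well known.

\begin{lemma}\label{lattice}
We have $r\leq c\log H$ and $\#A(\Q)_{\rm tors}\leq H^c$. The Gram
determinant, with respect to $\hh$, of any independent points of $A(\Q)$ is at
least $\exp(-c(\log H)^2)$. There are $r$ independent points of canonical
height at most $\Reg\cdot\exp(c(\log H)^2)$.
\end{lemma}
\begin{proof}
The field $\Q(A[2])$ has bounded degree and is unramified outside $2\Delta$, so
its discriminant and class number are at most $H^c$. The proof of the weak
Mordell--Weil theorem then gives $r\leq c\log H$. By \eqref{difference} at most
$H^c$ rational points satisfy $\hh\leq1$. This bounds the torsion. Applied to
the multiples of a point $P$ of infinite order, it gives $\hh(P)\geq H^{-c}$.

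Let $\mu_1,\dots,\mu_k$ be the successive minima of $\hh$ on a subgroup of rank
$k$. By Minkowski's second theorem, $\mu_1\cdots\mu_k$ is at most $k^k$ times
the Gram determinant of the subgroup. Since $\mu_i\geq H^{-c}$, this gives the
lower bound for determinants. The polarization $A\to A^\vee$ has degree
$\chi^2$, so the Gram determinant of $A(\Q)$ is at most $c^r\Reg$, and the same
inequality bounds $\mu_r$.
\end{proof}

\begin{theorem}\label{MW}
For every family of abelian varieties of dimension $g$ there is a
deterministic algorithm with input $b\in B(\Q)$ that, if it stops, returns the
torsion subgroup of $A(\Q)$ and a basis of $A(\Q)$ modulo torsion. It stops if
$\Sha[q]=0$ for some odd prime $q$. If $\Sha$ is finite, then its running time
is at most
$$
\exp\big(c\,(\log Z)^\kappa\big),\qquad Z=H\cdot\max(1,\Reg)\cdot\#\Sha,
$$
where $\kappa$ depends only on $g$.
\end{theorem}
\begin{proof}
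For $j=3,4,\dots$ we do the following. We compute the set $\Sigma_j$ of
rational points of height at most $2^j$ by Theorem~\ref{main}. For each odd
prime $q\leq j$, we compute cocycles $\xi\colon\Gal(E/\Q)\to A[q]$ representing
the Selmer group $\Sel^q(A)$ by Proposition~\ref{selmer}. For each $\xi$ and
each $P\in\Sigma_j$, we test whether $\xi$ represents the image of $P$, that is,
whether some $Q\in A(E)$ with $qQ=P$ satisfies $\sigma Q-Q=\xi_\sigma$ for all
$\sigma$. We leave the loop as soon as $\Sigma_j$ maps onto $\Sel^q(A)$ for
some $q$.

At that moment $\Sigma_j$ maps onto $A(\Q)/qA(\Q)$, so it contains $r$
independent points. Their canonical heights are at most $h_1=2^j+c\log H$. A
lattice of rank $r$ with $r$ independent vectors of length at most $\ell$ has a
basis of vectors of length at most $r\ell$. So one more search, up to height
$c(\log H)^2h_1$, yields a set $\Sigma$ that contains the torsion subgroup and
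a basis modulo torsion.

Let $\varepsilon=\exp(-c(\log H)^2)$ be the lower bound of
Lemma~\ref{lattice}. For all subsets of $\Sigma$ with at most $c\log H$
elements, we compute the Gram determinant with error less than
$\varepsilon/4$. This can be done with the estimate
$$
\big|\hh(P)-4^{-k}\hgt(2^kP)\big|\leq c\,4^{-k}\log H
$$
for some $k\leq c(j+\log H)\log H$. It tells us which subsets are independent,
and hence gives the torsion subgroup and $r$. The Gram determinant of $r$
independent points is that of $A(\Q)$ times the square of their index modulo
torsion. So $r$ independent points with the least computed determinant form a
basis.

Suppose $\Sha[q]=0$, so that $\Sel^q(A)=A(\Q)/qA(\Q)$. Let $P_1,\dots,P_r$ be
independent points as in the last statement of Lemma~\ref{lattice}. Reducing
modulo the $qP_i$, we see that every class contains a point of canonical
height at most $q^2r^2\Reg\cdot\exp(c(\log H)^2)$. Hence the loop ends. If
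$\Sha$ is finite, then some odd prime $q\leq c\log Z$ does not divide its
order, and the loop ends with $j\leq c(\log Z)^2$. By Theorem~\ref{main} and
Proposition~\ref{selmer}, the logarithm of the total time is at most $c$ times
a power of $j+\log H$ whose exponent depends only on $g$.
\end{proof}

The next corollary applies in particular to the two-coverings constructed
in~\cite{FTvL}.

\begin{corollary}
In any family of two-coverings $\pi\colon X\to A$, if $\Sha$ is finite, then one
can decide whether $X$ has a rational point, and find one if it does, within
the time bound of Theorem~\ref{MW}.
\end{corollary}
\begin{proof}
The set $\pi(X(\Q))$ is either empty or a coset of $2A(\Q)$. So it suffices to
compute the fibres of $\pi$ above a set of representatives of $A(\Q)/2A(\Q)$.
\end{proof}

We end by bounding $Z$ conditionally. The argument is that of
Manin~\cite{Manin}; sharper versions can be found in~\cite{Hindry,Surroca}.

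\begin{corollary}\label{BSD}
Suppose that the completed $L$-function of $A$ is entire of finite order and
satisfies the expected functional equation. Suppose also that $\Sha$ is finite
and that the conjecture of Birch and Swinnerton-Dyer holds for $A$, including
the formula for the leading coefficient. Then the algorithm of
Theorem~\ref{MW} computes $A(\Q)$ in time $\exp\big(c(\log H)^\kappa\big)$.
\end{corollary}
\begin{proof}
We show that $Z\leq H^c$. Let $\eta$ be the invariant differential form that
equals $dz_1\wedge\dots\wedge dz_g$ at $O$. It generates the invariant
$g$-forms over $\Z[1/\Delta]$. Let $L_\Delta$ be the $L$-function without its
Euler factors at the primes dividing $\Delta$. In the formulation of
Tate~\cite{Tate}, the conjecture states that the leading Taylor coefficient of
$L_\Delta$ at $1$ equals
$$
\frac{\#\Sha\cdot\Reg}{\#A(\Q)_{\rm tors}\cdot\#A^\vee(\Q)_{\rm tors}}
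\prod_{p\mid\Delta\infty}\int_{A(\Q_p)}|\eta|_p .
$$
The exponents of the conductor are bounded in terms of $g$, so the conductor
is at most $\Delta^c$. By the Phragm\'en--Lindel\"of principle we get
$|L_\Delta|\leq H^c$ on the circle of radius $1$ around $1$. So the leading
coefficient is at most $H^c$. Both torsion groups have order at most $H^c$, by
Lemma~\ref{lattice} and because $A^\vee$ has an isogeny of bounded degree to $A$.

By \eqref{values} and the implicit function theorem, $z_1,\dots,z_g$ map a
neighbourhood of $O$ in $A(\Q_p)$ onto a ball on which
$|\eta|_p\geq\frac12|dz_1\wedge\dots\wedge dz_g|_p$. We can take its radius to
be $|p\Delta|_p^c$ for $p\mid\Delta$, and $H^{-c}$ for $p=\infty$. So the
product of the integrals is at least $H^{-c}$, and
$\#\Sha\cdot\Reg\leq H^c$.

If $\Reg\geq1$ we are done. To treat the other case, we show that
$\Reg\geq H^{-c}$. By \eqref{difference} and $r\leq c\log H$, at most $H^c$
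rational points satisfy $\hh\leq4r$. The ball $\hh\leq r$ in $A(\Q)\otimes\R$
contains a unit cube, so it has volume at least $1$. By averaging, some
translate of it contains at least $\delta^{-1/2}$ lattice points, where
$\delta$ is the Gram determinant of $A(\Q)$. Their differences satisfy
$\hh\leq4r$, so $\delta\geq H^{-c}$. Since $\delta\leq c^r\Reg$, we get
$\Reg\geq H^{-c}$. Hence $\#\Sha\leq H^c$, and $Z\leq H^c$.
\end{proof}

\appendix

\section{Computing Selmer groups}\label{appendix}

Selmer groups are known to be computable. We need a bound for the running time
that is uniform in $b$ and $q$, and exhaustive search provides one.

\begin{proposition}\label{selmer}
Let $q$ be an odd prime and set $d_0=q^{4g^2+2g}$. In time $(qH)^{cd_0^4}$ one
can compute a list of Galois fields $E\supset\Q(A[q])$ and cocycles
$\xi\colon\Gal(E/\Q)\to A[q]$ whose classes are exactly the elements of
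$\Sel^q(A)$.
\end{proposition}
\begin{proof}
Every Selmer class is inflated from a Galois field $E\supset\Q(A[q])$ of degree
$d\leq d_0$ that is unramified outside $q\Delta$. As in the proof of
Proposition~\ref{reduction}, the discriminant of $E$ is at most $(q\Delta d)^d$
in absolute value. By Minkowski's theorem, $E$ is generated by an algebraic
integer whose conjugates have absolute value at most $(qH)^{cd}$. We run
through the at most $(qH)^{cd_0^3}$ possible minimal polynomials, factor their
discriminants by trial division, and keep those that define a field $E$ as
above. For each $E$ we list all cocycles $\xi$.

The image of $\xi$ in ${\rm H}^1(\Q_p,A)$ is trivial for $p\nmid q\Delta$,
because $\xi$ is unramified and $A$ has good reduction. It is trivial for
$p=\infty$ because $q$ is odd. Take $p\mid q\Delta$, let $K$ be a completion of
$E$ above $p$, and set $G=\Gal(K/\Q_p)$. We have to decide whether the
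restriction of $\xi$ to $G$ is a coboundary in $A(K)$.

Represent points of $\P^M(K)$ by vectors of norm $1$, and set
$\dist(x,y)=\max_{i,j}|x_iy_j-x_jy_i|_p$. Let $x\oplus y$ be the point given by
an addition law whose value at $(x,y)$ has the largest norm. If
$\delta=|p\Delta|_p^c$ with $c$ a large enough integer, then the coefficients
of the equations of $A$ have absolute value at most $\delta^{-1}$, and the
following hold for all $0<\varepsilon\leq\delta$.
\begin{enumerate}
\item If the equations of $A$ have absolute value at most $\varepsilon\delta$
at $x'$, then $\dist(x',x)\leq\varepsilon$ for some $x\in A(K)$.
\item If $x,y\in A(K)$ and $\dist(x',x)\leq\varepsilon$, then
$\dist(x'\oplus y,x+y)\leq\varepsilon/\delta$.
\item There is a torsion-free $G$-stable subgroup $A_1\subset A(K)$ such that
$dA_1$ contains every $x\in A(K)$ with $\dist(x,O)\leq|d|_p\delta$.
\end{enumerate}
Each of these follows from \eqref{values}, applied to finitely many identities
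over $R$. For (1), cover the abelian scheme, within each affine chart, by
finitely many principal open sets on which it is defined by $M-g$ equations
with an invertible Jacobian minor. The functions defining these sets generate
the unit ideal modulo the equations. So one of them is at least a fixed power
of $|\Delta|_p$ at $x'$, and Hensel's lemma applies. For (2), the identities
expressing completeness of the addition laws bound the largest law from below
in the same way. For (3), the implicit function theorem shows that the affine
coordinates and the group law are power series in $z_1,\dots,z_g$ whose
coefficients of degree $k\geq1$ have absolute value at most $|\Delta|_p^{-ck}$.
After scaling the $z_i$ by a fixed power of $\Delta$, the formal group law is
integral. The logarithm then maps the points with parameters in $p^2\O_K$
isomorphically and isometrically onto $(p^2\O_K)^g$, and we let $A_1$ be the
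group of these points.

Now set $\varepsilon=|d|_p\delta^3$. Let $x'$ run through representatives of
the vectors of norm $1$ modulo those of norm at most $\varepsilon\delta^2$;
there are at most $(qH)^{cd}$ of these. We accept $\xi$ at $p$ if some $x'$
satisfies the hypothesis of (1) and
$$
\dist(\sigma x',x'\oplus\xi_\sigma)\leq\varepsilon/\delta
\qquad\mbox{for all }\sigma\in G .
$$
If $\xi_\sigma=\sigma x-x$ for some $x\in A(K)$, then the representative of $x$
passes this test by (2). Conversely, suppose that $x'$ passes, and take $x$ as
in (1). By (2) we have $\dist(\sigma x,x+\xi_\sigma)\leq\varepsilon/\delta$, and
by (2) again
$$
\dist(\sigma x-x-\xi_\sigma,O)\leq\varepsilon/\delta^2=|d|_p\delta .
$$
By (3), the cocycle $\sigma\mapsto\sigma x-x-\xi_\sigma$ is $d$ times a cocycle
with values in $A_1$. Since $\#G$ divides $d$, it is a coboundary, and so
is~$\xi$. Thus the test is correct, and we output the cocycles that are
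accepted at all $p\mid q\Delta$.
\end{proof}

\end{document}
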